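# Volume-filling symplectic embeddings of long polydisks and the cutting stock problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when a finite collection of long four-dimensional polydisks can asymptotically fill a long polydisk. This happens if and only if the corresponding cutting stock problem has a solution without waste. The same criterion decides when one long toric domain bounded by a decreasing step function asymptotically fills another. The widths are arbitrary real numbers, and deciding whether given integer widths permit a filling is NP-complete. The proof produces an infinite hierarchy of obstructions beyond ECH capacities, by realizing every Chvátal–Gomory cut with holomorphic curves.

**Contents.** 1. Introduction. 2. Embedding long polydisks. 3. Prospects on extending Theorem 1.3.

## 1. Introduction

The capacities coming from embedded contact homology (ECH) decide when a four-dimensional concave toric domain embeds into a convex one [CG]. For balls and ellipsoids in a ball, the obstructions disappear once the balls are equal and numerous [Bi] or the ellipsoid is long [MSch], and only volume remains.

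Much less is known when the domain is a polydisk. Obstructions stronger than ECH capacities were found by Hind–Lisi [HL] and Hutchings [H2]. They were developed by Christianson–Nelson [CN], Digiosia–Nelson–Ning–Weiler–Yang [DNNWY], Miranda–Salomão–Trejos [MST] and Hind–Zhang [HZ], and extended to disjoint unions by Coyne [Co]. The sharp polydisk results in these papers concern ranges where the best embedding is an inclusion, a side-by-side placement, or a single fold.

Here we consider the opposite situation, in which there are arbitrarily many polydisks, folded arbitrarily often, and the target is to be filled. In Section 2 we solve this problem in the limit of long domains. The answer is arithmetic. In Section 3 we show that no finite part of our hierarchy of obstructions suffices, even for three polydisks, and we say what remains open.

### 1.1. Volume-filling embeddings of long polydisks

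Let $D(a)\subset\mathbb C$ be the closed disk of area $a$. We call $a$ the *length* and $w$ the *width* of the polydisk $P(a,w)=D(a)\times D(w)$. We write $X\hookrightarrow X'$ if $X$ symplectically embeds into $X'$, and $cX$ for $X$ with all areas multiplied by $c$. Inequalities between vectors are coordinatewise, and $\mathbf 1=(1,\dots,1)$.

**Definition 1.1.** For $a,w\in\mathbb R^n_{>0}$ put
$$Y(a,w)=\coprod_{i=1}^n P(a_i,w_i).$$
If $w_1\ge\dots\ge w_n$, define the *step domain*
$$X(a,w)=\bigcup_{i=1}^n P(a_1+\dots+a_i,\,w_i)\subset\mathbb C^2 .$$

Both have volume $a\cdot w$. A disk embeds in any annulus of larger area, so $cY(a,w)\hookrightarrow X(a,w)$ for every $c<1$.

Now think of rolls of paper of lengths $b_j$ and widths $s_j$. They are to be slit lengthwise so as to produce total length $a_i$ of width $w_i$. This is the cutting stock problem, in the linear programming form of Gilmore and Gomory [GG].

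**Definition 1.2.** Let $a,w\in\mathbb R^n_{>0}$ and $b,s\in\mathbb R^p_{>0}$. A *cutting plan* for $(a,w)$ from $(b,s)$ is a collection of numbers $\tau_{j,m}\ge0$, indexed by $1\le j\le p$ and by the $m\in\mathbb Z^n_{\ge0}$ with $m\cdot w\le s_j$, such that
$$\sum_m\tau_{j,m}\le b_j\quad\text{for all } j,\qquad \sum_{j,m}\tau_{j,m}\,m\ge a .$$

If $a\cdot w=b\cdot s$, then a plan can only use vectors with $m\cdot w=s_j$. Our main result is the following.

**Theorem 1.3.** *Let $X(a,w)$ and $X(b,s)$ be step domains of equal volume, and put*
$$c(T)=\inf\{c\mid X(Ta,w)\hookrightarrow cX(Tb,s)\}.$$
*If there is a cutting plan for $(a,w)$ from $(b,s)$, then $\lim_{T\to\infty}c(T)=1$. If there is none, then $\liminf_{T\to\infty}c(T)>1$. The same holds with $Y(Ta,w)$ in place of $X(Ta,w)$.*

When $c(T)\to1$ we say that the domain *asymptotically fills* the target. In particular, polydisks $P(Ta_i,w_i)$ of total volume $Ts$ asymptotically fill $P(T,s)$ if and only if
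$$a\in\operatorname{conv}\{m\in\mathbb Z^n_{\ge0}\mid m\cdot w=s\}.$$

The obstruction comes from an estimate that holds for all lengths. Given positive integers $d_1,\dots,d_n\le k$, let $\mathcal L_{d,k}(a)$ be the least $b$ for which there is a cutting plan for $(a,d)$ from the single roll $(b,k)$. This function is continuous and homogeneous of degree one.

**Theorem 1.4.** *Let $d_1,\dots,d_n\le k$ be positive integers, and let $w_i,s>0$ satisfy $d_is<(k+1)w_i$ for all $i$. There is a constant $K=K(d,k,w,s)$ with the following property. If $Y(a,w)\hookrightarrow P(b,s)$ and $V=kb-d\cdot a$, then*
$$V\ge-K\qquad\text{and}\qquad \mathcal L_{d,k}(a)\le b+K(1+|V|).$$

**Corollary 1.5.** *Let $w_1,\dots,w_n\le s$ be positive integers.*

1. *Fix $0<\varepsilon<1$. Let $\delta(a)=s\mathcal L_{w,s}(a)-w\cdot a$ be the waste of an optimal cutting plan, and let*
$$W(a)=\inf\{sb-w\cdot a\mid Y(a,w)\hookrightarrow P(b,s+\varepsilon)\}.$$
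*Then $\delta(a)/K-K\le W(a)\le\delta(a)+K$, for a constant $K$ independent of $a$.*
2. *Finitely many long polydisks with widths among the $w_i$ can asymptotically fill $P(T,s)$ if and only if $s$ is a nonnegative integer combination of the $w_i$. Deciding this, given $(w,s)$, is NP-complete.*

A hardness result of a different kind, for the Ekeland–Hofer–Zehnder capacity in unbounded dimension, is due to Leipold and Vallentin [LV].

### 1.2. Comparison with obstructions from ECH capacities

A cutting plan from a single roll $(b,s)$ implies
$$\sum_i a_i\lfloor\theta w_i\rfloor\le b\lfloor\theta s\rfloor\qquad\text{for all }\theta>0. \tag{1.1}$$
These inequalities form the first level of our hierarchy. Counts of equally spaced circles of the same form occur in Hofer geometry, through link spectral invariants [PoS, CGHMSS]. In the long limit, ECH capacities see nothing beyond this level.

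**Proposition 1.6.** *If (1.1) holds, then for all $N$ and $T$,*
$$c_N(Y(Ta,w))\le\Big(1+\frac{s}{Tb}\Big)\,c_N(P(Tb,s)).$$

*Proof.* By [H1],
$$c_N(P(A,w))=\min\{Ay+wx\mid x,y\in\mathbb Z_{\ge0},\ (x+1)(y+1)\ge N+1\},$$
and $c_N$ of a disjoint union is the maximum of $\sum c_{N_i}$ over $\sum N_i=N$.

Let $(x,y)$ attain the minimum for $P(Tb,s)$. Put $\theta=(y+1)/s$ and $y_i=\lceil\theta w_i\rceil-1$. Applying (1.1) slightly below $\theta$ gives $\sum a_iy_i\le by$. Given the $N_i$, take $x_i=\lfloor N_i/(y_i+1)\rfloor$, so that $w_ix_i\le N_i/\theta$. Then
$$c_N(Y(Ta,w))\le Tby+\frac{Ns}{y+1}.$$
If $y=0$, the right side equals $c_N(P(Tb,s))$. If $y\ge1$, it is at most $c_N(P(Tb,s))+s$, and $c_N(P(Tb,s))\ge Tb$. ∎

**Example 1.7.** The union $P(2T,9)\sqcup P(2T,5)\sqcup P(3T,4)$ has the same volume as $P(2T,20)$. It satisfies (1.1), by Proposition 3.1 with $R=1$. Hence the lower bound on $c(T)$ from ECH capacities and volume tends to $1$. However, $20-9$ is not a nonnegative integer combination of $9$, $5$ and $4$. So there is no cutting plan, and $\liminf c(T)>1$.

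### 1.3. Review of cutting planes and curve counts

For a rational polytope $Q\subset\mathbb R^n$ and $\alpha\in\mathbb Z^n$, the inequality
$$\alpha\cdot m\le\Big\lfloor\max_{m'\in Q}\alpha\cdot m'\Big\rfloor$$
is called a *Chvátal–Gomory cut*. Let $Q'\subset Q$ be the set satisfying all cuts, and let $Q^{(R)}$ be the result of repeating this operation $R$ times.

**Theorem 1.8** ([Chv], [Schr, §23.1]). *The set $Q'$ is defined by finitely many cuts. For some $R$, the polytope $Q^{(R)}$ is the convex hull of $Q\cap\mathbb Z^n$.*

We use this in the following form.

**Lemma 1.9.** *Let $d_1,\dots,d_n\le k$ be positive integers. There is a finite sequence of pairs $(d^j,k^j)\in\mathbb Z^n_{\ge0}\times\mathbb Z_{\ge1}$ with $d^j\le k^j\mathbf 1$, starting from $(d^0,k^0)=(d,k)$, such that:*

1. *For each $j>0$, some nonnegative linear combination $(u,v)$ of the earlier pairs satisfies $d^j\le u$ and $v<k^j+1$.*
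2. *The inequalities $m\ge0$ and $d^j\cdot m\le k^j$ define the convex hull of $\{m\in\mathbb Z^n_{\ge0}\mid d\cdot m\le k\}$.*

*Proof.* Start with $Q=\{m\ge0\mid d\cdot m\le k\}$. Suppose that $Q^{(R)}$ is defined by $m\ge0$ and the pairs listed so far. Take finitely many cuts defining $Q^{(R+1)}$.

Decreasing a coordinate to zero preserves $Q^{(R)}$. So replacing the negative entries of $\alpha$ by zero does not change its maximum over $Q^{(R)}$, and it strengthens the cut on $m\ge0$. We may therefore assume $\alpha\ge0$ and $\alpha\ne0$.

Linear programming duality gives a nonnegative combination $(u,v)$ of the listed pairs with $\alpha\le u$ and $v=\max_{Q^{(R)}}\alpha\cdot m$. The unit vectors lie in $Q^{(R)}$, so $\alpha_i\le\lfloor v\rfloor$. Append the pairs $(\alpha,\lfloor v\rfloor)$. By Theorem 1.8, finitely many rounds suffice. ∎

Next let $M=S^2\times S^2$, with factors of areas $b$ and $s$. Write $(k,l)$ for the class $k[S^2\times\mathrm{pt}]+l[\mathrm{pt}\times S^2]$. It has area $kb+ls$, and $(k,l)\cdot(k',l')=kl'+k'l$.

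For $k,l\ge1$ put $r=kl+k+l$. Given a tame almost complex structure $J$, let $\overline{\mathcal M}$ be the compact space of $J$-holomorphic stable maps in class $(k,l)$, of genus $(k-1)(l-1)$, with $r$ marked points. Let $\mathrm{ev}:\overline{\mathcal M}\to M^r$ be the evaluation map. The following fact is standard.

**Theorem 1.10.** *For every tame $J$, the pullback under $\mathrm{ev}$ of the point class is nonzero in the Čech cohomology $\check H^{4r}(\overline{\mathcal M};\mathbb Q)$.*

Indeed, the virtual fundamental class is a linear functional on this group. Its value on the pullback is a Gromov–Witten invariant, which is independent of $J$ [Pa, §9.3]. For the product complex structure, exactly one divisor in class $(k,l)$ passes through $r$ general points. It is smooth and connected, of genus $g=(k-1)(l-1)$. It is unobstructed because its normal bundle has degree $2kl>2g-2$. So the invariant is $1$.

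**Lemma 1.11.** *If $f:\overline{\mathcal M}\to M^r$ is continuous and null-homotopic, then $f(u)=\mathrm{ev}(u)$ for some $u$.*

*Proof.* Otherwise $(\mathrm{ev},f)$ misses the diagonal of $M^r\times M^r$, so it pulls the diagonal class back to zero. Deforming $f$ to a constant contradicts Theorem 1.10. ∎

**Remark 1.12.** The proof of Theorem 1.4 runs as follows. A curve in $M$ crosses the $i$th polydisk $y_i$ times lengthwise and $x_i$ times crosswise. Its area gives the action inequality of Hutchings' criterion [H2].

When $|V|$ is small compared with the lengths, we find a curve with at least $d_i$ lengthwise crossings, in a class $(k,l)$ with $l$ also small. Positivity of intersections with this curve gives a new inequality for the numbers $x_i$ of every other curve. The new inequality can take the place of the action inequality, so the argument can be repeated. Each repetition performs one cut.

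The use of closed curves through points in place of ECH is in the spirit of [H3]. Intersection positivity is used to supplement Hutchings' criterion in [Co], and to obstruct Lagrangian packings in [HK].

## 2. Embedding long polydisks

In Sections 2.1–2.3 we fix an embedding of $Y(a,w)$ into the interior of $P(b,s)$ and study curves that cross it. Section 2.4 constructs embeddings from cutting plans. Section 2.5 proves the main results.

### 2.1. Limit curves and the action inequality

Identify the interior of $P(b,s)$ with the complement in $M$ of $S^2\times\{\infty\}$ and $\{\infty\}\times S^2$. Fix a neighborhood $U$ of these two spheres whose closure misses the embedded polydisks.

Let $\sigma$ be the Fubini–Study form of area one on $\mathbb C$. The interiors of the polydisks give disjoint symplectic embeddings
$$\psi_i:(\mathbb C^2,\ a_i\sigma\oplus w_i\sigma)\longrightarrow M.$$
For each $\nu\in\mathbb N$ choose a compatible almost complex structure $J_\nu$ on $M$. We require that it is the product structure on $U$, and that each $\psi_i$ is holomorphic on the ball of radius $\nu$.

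A *$J_\nu$-curve* is a finite sum of irreducible closed $J_\nu$-holomorphic curves with positive integer coefficients. We use the same symbol for its support. By positivity of intersections [MS, Thm. 2.6.3] with the two spheres at infinity, every component has class $(k,l)$ with $k,l\ge0$.

**Definition 2.1.** A *limit curve* $Z$ of class $(k,l)$ consists of an infinite set $\mathcal N\subset\mathbb N$ and $J_\nu$-curves $Z_\nu$ of class $(k,l)$ for $\nu\in\mathcal N$. We require that, for each $i$, the sets $\psi_i^{-1}(Z_\nu)$ converge locally in the Hausdorff sense to a set $Z^i\subset\mathbb C^2$.

**Lemma 2.2.** *Every sequence of $J_\nu$-curves in a fixed class $(k,l)$, with $\nu\to\infty$, has a subsequence that is a limit curve. For any limit curve $Z$ of this class, each $Z^i$ is an algebraic curve, possibly empty. If its reduced equation has degree $x_i(Z)$ in $z_1$ and degree $y_i(Z)$ in $z_2$, then*
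$$a\cdot y(Z)+w\cdot x(Z)\le kb+ls. \tag{2.1}$$

*Proof.* On any fixed ball, the sets $\psi_i^{-1}(Z_\nu)$ are eventually analytic curves of bounded area. By Bishop's compactness theorem [Bis], a subsequence converges to analytic curves $Z^i$ of total area at most $kb+ls$.

Since $Z^i$ has finite Fubini–Study area, its closure in $\mathbb{CP}^1\times\mathbb{CP}^1$ is analytic by Bishop's extension theorem [Bis]. It is therefore algebraic. It has degree $y_i$ over the first factor and $x_i$ over the second, so its area is $a_iy_i+w_ix_i$. ∎

A *horizontal line* is a set $\mathbb C\times\{z_2\}$. We will use three elementary facts:

- A horizontal line not contained in $Z^i$ meets it in at most $x_i(Z)$ points.
- All but finitely many horizontal lines meet $Z^i$ in exactly $x_i(Z)$ points.
- A horizontal line contained in $Z^i$ meets the other components in at most $x_i(Z)$ points.

### 2.2. Curves that run the length of the polydisks

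Fix an integer $k\ge1$, a vector $d\in\mathbb Z^n_{\ge0}$ with $d\le k\mathbf 1$, and real numbers $E$ and $0\le v<k+1$. Assume the following about limit curves $Z$ of class $(k,l)$, where $l$ is arbitrary.

- **(A)** The quantity $d\cdot x(Z)-vl$ is bounded above, uniformly in $Z$ and $l$.
- **(B)** It is at most $E$ whenever $y(Z)\ge d$.

Put
$$\ell=\frac{E+2n(k+1)}{k+1-v}. \tag{2.2}$$

**Proposition 2.3.** *Assume (A) and (B). Fix an infinite set $\mathcal N\subset\mathbb N$ and, for each $i$, a collection of $d_i$ distinct horizontal lines. Then there is a limit curve $C$, indexed by a subset of $\mathcal N$, of class $(k,l)$ with $0\le l\le\ell$, such that each $C^i$ contains the chosen lines.*

*Proof.* Call a limit curve $Z$ of class $(k,l)$ *crowded* if
$$d\cdot x(Z)\ge(k+1)(l-2n).$$
By (A), there is an integer $L\ge1$ such that every crowded limit curve has $l<L$. By (B), a crowded limit curve with $y(Z)\ge d$ has $l\le\ell$.

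*Step 1: a family of point constraints.* For each $i$, list the points of the chosen lines with $z_1=1$, then those with $z_1=2$, and so on. Call this sequence $q_{i,1},q_{i,2},\dots$. If $d_i=0$, take any sequence in $\mathbb C^2$. Choose distinct spheres $F_{ij}\subset U$ of the form $\{\mathrm{pt}\}\times S^2$, for $1\le i\le n$ and $1\le j\le L$.

We use the class $(k,nL)$, for which $r=(k+1)nL+k$. Define $\gamma:[0,L]^n\to M^r$ as follows. The last $k$ points of $\gamma(t)$ are fixed arbitrarily. The others form groups of $k+1$ points, indexed by $(i,j)$:

- For $t_i\le j-1$, the group consists of $k+1$ fixed distinct points of $F_{ij}$.
- For $t_i\ge j$, it consists of the points $\psi_i(q_{i,\mu})$ with $(j-1)(k+1)<\mu\le j(k+1)$.
- For $j-1\le t_i\le j$, it moves along an embedded arc in $M^{k+1}$.

The map $\gamma$ is continuous and injective. By Tietze's theorem, there is a continuous map $\rho:M^r\to[0,L]^n$ with $\rho\circ\gamma=\mathrm{id}$.

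*Step 2: choosing the constraints.* Let $\Gamma_i\subset M$ be the image under $\psi_i$ of the parts $|z_1|\le1$ of the chosen lines. Fix a Riemannian metric on $M$. For a curve $Z$ put
$$e_i(Z)=\max_{p\in\Gamma_i}\operatorname{dist}(p,Z),$$
with $e_i=0$ if $d_i=0$. Gromov convergence implies Hausdorff convergence of images, so $e=(e_1,\dots,e_n)$ is continuous on $\overline{\mathcal M}$.

Fix $\varepsilon>0$ smaller than the distance from $\bigcup\Gamma_i$ to $\bigcup F_{ij}$. Let $\kappa:\mathbb R^n\to[0,L]^n$ be the nearest point projection. For each $\nu\in\mathcal N$, apply Lemma 1.11 to $J_\nu$ and the map
$$f(u)=\gamma\Big(\kappa\big(\rho(\mathrm{ev}(u))+e(u)-\varepsilon\mathbf 1\big)\Big),$$
which factors through a cube. We obtain $u$ and $t$, depending on $\nu$, with $\mathrm{ev}(u)=\gamma(t)$ and $t=\kappa(t+e(u)-\varepsilon\mathbf 1)$. Therefore
$$t_i>0\ \Rightarrow\ e_i\ge\varepsilon,\qquad\qquad t_i<L\ \Rightarrow\ e_i\le\varepsilon. \tag{2.3}$$

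If $j>\lceil t_i\rceil$, then $u$ passes through $k+1$ distinct points of $F_{ij}$. Its intersection number with $F_{ij}$ is $k$, so its image contains $F_{ij}$. Remove one copy of each such sphere from the cycle represented by $u$.

This leaves a $J_\nu$-curve $Z_\nu$ of class $(k,l)$ with $l=\sum\lceil t_i\rceil$. It contains $\psi_i(q_{i,\mu})$ for $\mu\le(k+1)\lfloor t_i\rfloor$. By the choice of $\varepsilon$, it still satisfies (2.3).

*Step 3: the limit is crowded.* Pass to a subsequence on which all $\lfloor t_i\rfloor$ and $\lceil t_i\rceil$ are constant and the $Z_\nu$ form a limit curve $Z$.

If $t_i>0$, then by (2.3) one of the chosen lines is not contained in $Z^i$. That line contains at least $\big\lfloor(k+1)\lfloor t_i\rfloor/d_i\big\rfloor$ points of $Z^i$. Hence
$$d_i\,x_i(Z)\ge(k+1)\lfloor t_i\rfloor-d_i\ge(k+1)(\lceil t_i\rceil-2).$$
This also holds when $t_i=0$. Summing over $i$ shows that $Z$ is crowded. Thus $l<L$, so every $t_i<L$. By (2.3), $e_i(Z_\nu)\le\varepsilon$ for every $i$.

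*Step 4: letting $\varepsilon\to0$.* Carry out this construction for a sequence $\varepsilon\to0$. We claim that eventually $y(Z)\ge d$.

If not, then for some $i$ we have $y_i(Z)<d_i$ infinitely often. The equations of these curves $Z^i$ have bounded degree, by (2.1) and $l<L$. After normalization, a subsequence converges to a nonzero polynomial of degree less than $d_i$ in $z_2$. For small $\varepsilon$, every point of $\Gamma_i$ is within $\varepsilon$ of $\psi_i(Z^i)$. So the limiting polynomial vanishes on $d_i$ horizontal disks, which is impossible.

Thus $l\le\ell$ for all small $\varepsilon$ in the sequence. For each such $\varepsilon$ select one of the curves $Z_\nu$, in such a way that $\nu$ increases. By Lemma 2.2, a subsequence is a limit curve $C$ of class $(k,l)$ with $l\le\ell$. We have $\Gamma_i\subset\psi_i(C^i)$, so $C^i$ contains the chosen lines. ∎

### 2.3. Rounding by positivity of intersections

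The next proposition lowers the coefficient $v<k+1$ in (B) to $k$. Its conclusion applies to limit curves of every class, which is what allows it to be iterated.

**Proposition 2.4.** *Assume (A) and (B). Then $\ell\ge0$ and*
$$d\cdot a\le kb+s\ell. \tag{2.4}$$
*Moreover, every limit curve $Z$, of any class $(k',l')$, satisfies*
$$d\cdot x(Z)\le kl'+(k'+v)\ell+E. \tag{2.5}$$

*Proof.* Any curve $C$ from Proposition 2.3 has $y(C)\ge d$ and $0\le l\le\ell$. So $\ell\ge0$, and (2.1) gives (2.4). Also, (B) gives
$$d\cdot x(C)\le v\ell+E. \tag{2.6}$$

Now let $Z$ be given, indexed by $\mathcal N$. For each $i$ choose $d_i$ horizontal lines that meet $Z^i$ in exactly $x_i(Z)$ points. Take $C$ for these lines and this $\mathcal N$.

Let $Z'_\nu$ be obtained from $Z_\nu$ by deleting all components that it shares with $C_\nu$. Pass to a subsequence on which the $Z'_\nu$ form a limit curve $Z'$. Then
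$$Z'^i\subset Z^i\subset Z'^i\cup C^i .$$

Call a point of $Z^i$ on a chosen line *good* if it lies on no other component of $C^i$. Each chosen line carries at least $x_i(Z)-x_i(C)$ good points.

Near a good point $p$ we have $Z^i\cap C^i=\{p\}$. Hence $Z'^i=Z^i$ near $p$, and $p$ is an isolated point of $Z'^i\cap C^i$. Such an intersection persists. To see this, describe $Z'_\nu$ and $C_\nu$ near $p$ by Weierstrass polynomials, whose degrees are bounded by the area bound. A subsequence converges to a pair of functions with an isolated common zero at $p$. This zero has positive local degree, so $Z'_\nu$ and $C_\nu$ meet near $\psi_i(p)$ for large $\nu$ in the subsequence.

The curves $Z'_\nu$ and $C_\nu$ have no common component, and the deleted components have classes with nonnegative entries. Positivity of intersections now gives
$$d\cdot x(Z)-d\cdot x(C)\le[Z'_\nu]\cdot[C_\nu]\le(k',l')\cdot(k,l)\le kl'+k'\ell .$$
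Adding (2.6) proves (2.5). ∎

### 2.4. Embeddings from cutting plans

The following construction is a version of symplectic folding [Sch]. Its counterpart in Hofer geometry is Sikorav's trick; see [PoS, BFPS].

**Proposition 2.5.** *Given nonincreasing width vectors $w$ and $s$, and $\varepsilon>0$, there is a constant $K$ with the following property. If there is a cutting plan for $(a,w)$ from $(b,s)$, then*
$$X(a,w)\hookrightarrow X(b+K\mathbf 1,\ s+\varepsilon\mathbf 1).$$

*Proof.* Let $\Sigma$ be the interior of $D(s_1+\varepsilon)$. Call an index $i$ *wide* if $2w_i>s_1$.

*Step 1: an immersed disk.* For each pair $(j,m)$ with $m\cdot w\le s_j$, draw a round disk centered on the horizontal axis of the plane. We call these disks *blocks*, and take them disjoint. Over the block $(j,m)$ place $m_i$ copies of it, called *sheets of type $i$*. A block carries at most one sheet of wide type. Draw the blocks with a wide sheet first, in increasing order of that type.

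List all sheets in increasing order of type, with the wide sheets in the order of their blocks. Join each sheet to the next by an arc between the boundaries of their blocks, and give the arc the type of the later sheet. If this type is wide, the two blocks are adjacent, and we use the segment of the axis between them. Otherwise we use an embedded arc in the upper half plane, outside the blocks.

Put the arcs in general position and thicken them to thin bands. Bands of wide type cross nothing. The abstract union $S$ of the sheets and bands is a disk, with an immersion $\iota:S\to\mathbb R^2$. The union $S_i$ of the sheets and bands of type at most $i$ is also a disk.

*Step 2: disks in the fiber.* To each sheet of type $i$ over $(j,m)$ assign an area-preserving embedding of $D(w_i)$ into the interior of $D(s_j+\varepsilon)$. Since $m\cdot w\le s_j$, the embeddings over one block can be taken disjoint. At each crossing of two bands, assign disjoint area-preserving embeddings into $\Sigma$ of the disks of their types. This is possible because neither type is wide.

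The crossings cut the bands into pieces. At the two ends of a piece of type $i$ we have embeddings $g_0,g_1:D(w_i)\to\Sigma$, after restricting one of them if necessary. Choose a compactly supported Hamiltonian $H_t$ on $\Sigma$, vanishing for $t$ near $0$ and $1$, whose flow $\phi_t$ satisfies $\phi_1g_0=g_1$. Our sign convention is $\omega(X_H,\cdot)=-dH$.

Across each piece draw a box with positively oriented coordinates $(t,h)\in[0,1]\times[-h_0,h_0]$, where $h_0>1+\max|H|$. We take the boxes disjoint, and such that each meets $\iota(S)$ only in its own piece, as the strip $|h|\le1$.

*Step 3: the area form.* Choose closed disks $G_1,\dots,G_p$ in the plane, each in the interior of the next, such that:

- $G_1$ contains all bands and boxes;
- each block $(j,m)$ lies in $G_j$ and contains a small disk, its *core*, disjoint from $G_{j-1}$, where $G_0=\emptyset$.

Such disks are obtained from large disks by removing thin channels that enter the blocks from below.

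Fix an area form on the plane equal to $dt\wedge dh$ on the boxes, and let $K$ be the area of $G_p$. So far nothing depends on $a$, $b$ or the plan. Now increase the form inside the core of $(j,m)$ by total area $\tau_{j,m}$. Then
$$\operatorname{area}(S_i)>a_1+\dots+a_i,\qquad \operatorname{area}(G_j)\le b_1+\dots+b_j+K,$$
where $S$ carries the pulled-back form. By Moser's theorem,
$$X(a,w)\hookrightarrow\bigcup_i S_i\times D(w_i),\qquad \bigcup_j G_j\times D(s_j+\varepsilon)\hookrightarrow X(b+K\mathbf 1,\ s+\varepsilon\mathbf 1).$$

*Step 4: the embedding.* It remains to embed the first of these unions into the second. Away from the boxes, send $(q,z)$ to $(\iota(q),g(z))$, where $g$ is the assigned embedding, extended as a constant up to the boxes. In a box use
$$(t,h,z)\longmapsto\big(t,\ h+H_t(\phi_tg_0(z)),\ \phi_tg_0(z)\big).$$
These formulas are symplectic and agree near the ends of the boxes. The map is injective, because the fiber disks are disjoint wherever $\iota$ is not injective, and each box is used by only one piece. Its image lies in $\bigcup_jG_j\times D(s_j+\varepsilon)$. ∎

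### 2.5. Proofs of the main results

*Proof of Theorem 1.4.* Increase $b$ by one, and increase $s$ by a fixed amount that preserves the inequalities $d_is<(k+1)w_i$. This only affects $K$, and it puts us in the setting of Section 2.1. Below, implied constants depend only on $(d,k,w,s)$.

Call a pair $(u,v)\in\mathbb R^n_{\ge0}\times\mathbb R_{\ge0}$ *valid with error $E'$* if every limit curve $Z$, of any class $(k',l')$, satisfies
$$u\cdot x(Z)\le vl'+(k'+1)E'.$$
A nonnegative combination of valid pairs is valid, with the same combination of errors.

Put $\theta=\max_i d_i/w_i$ and $v=\theta s$, so that $v<k+1$. By (2.1), a limit curve of class $(k,l)$ satisfies
$$d\cdot x(Z)\le\theta\,w\cdot x(Z)\le vl+\theta\big(kb-a\cdot y(Z)\big).$$
So (A) holds, and (B) holds with $E=\theta V$. Proposition 2.4 gives $\ell\ge0$, that is,
$$V\ge-2n(k+1)/\theta .$$
Also $\ell=O(1+|V|)$ by (2.2). Hence (2.5) shows that $(d,k)$ is valid with error $O(1+|V|)$.

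Now follow the sequence of Lemma 1.9. Suppose that all pairs before $(d^j,k^j)$ are valid with error $O(1+|V|)$. Then so is a pair $(u,v)$ with $d^j\le u$ and $v<k^j+1$. Thus (A) and (B) hold for $(d^j,k^j)$ and this $v$, with $E=O(1+|V|)$. By Proposition 2.4, the pair $(d^j,k^j)$ is valid with error $O(1+|V|)$, and
$$d^j\cdot a\le k^jb+O(1+|V|).$$

By induction this holds for every $j$. There are finitely many pairs, and each $k^j\ge1$. So for a suitable $K$, the vector $a/(b+K(1+|V|))$ satisfies all the inequalities in Lemma 1.9(2). It is therefore a convex combination of vectors $m\in\mathbb Z^n_{\ge0}$ with $d\cdot m\le k$. This is the stated bound on $\mathcal L_{d,k}(a)$. ∎

The next lemma passes from integer widths to real ones.

**Lemma 2.6.** *Suppose $a\cdot w=bs$ and $w_i<s$ for all $i$. Suppose that $Y(Ta,w)\hookrightarrow cP(Tb,s)$ along a sequence with $T\to\infty$ and $c\to1$. Then $a/b$ is a convex combination of vectors $m\in\mathbb Z^n_{\ge0}$ with $m\cdot w=s$.*

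*Proof.* Normalize $b=1$ and put $\xi=w/s$, so that $\xi\cdot a=1$. Call an integer pair $(d,k)$ *admissible* if $1\le d_i\le k$ and $d_i<(k+1)\xi_i$ for all $i$.

For an admissible pair, apply Theorem 1.4 with a fixed target width slightly greater than $s$. Dividing by $T$ and passing to the limit gives
$$d\cdot a\le k,\qquad\text{and}\qquad d\cdot a=k\ \Rightarrow\ \mathcal L_{d,k}(a)\le1. \tag{2.7}$$

Every integer pair with $k$ sufficiently large and $|d-k\xi|$ sufficiently small is admissible. By Dirichlet's theorem, there are integer pairs $(d^j,k^j)$ with $k^j\to\infty$ and $\eta^j=d^j-k^j\xi\to0$. Fix a large $j$. Then $(d^j,k^j)$ is admissible, and so is $(d^{j'}-d^j,\ k^{j'}-k^j)$ for all sufficiently large $j'$. By (2.7),
$$\eta^j\cdot a\le0,\qquad(\eta^{j'}-\eta^j)\cdot a\le0 .$$
Letting $j'\to\infty$ gives $\eta^j\cdot a=0$, that is, $d^j\cdot a=k^j$.

By (2.7) again, $a\le\sum\tau_mm$ with $\sum\tau_m\le1$ and $d^j\cdot m\le k^j$. Pairing with the positive vector $d^j$ forces equality throughout. So $a$ is a convex combination of vectors $m$ with $d^j\cdot m=k^j$.

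For large $j$, these vectors lie in the fixed finite set given by $m_i\le2/\xi_i$. They satisfy $m\cdot\xi-1=-m\cdot\eta^j/k^j$, which tends to zero. Hence $m\cdot\xi=1$ once $j$ is large enough. ∎

*Proof of Theorem 1.3.* Write $c_X$ and $c_Y$ for the two versions of $c$. The volume constraint and the observation after Definition 1.1 give $1\le c_Y\le c_X$.

If a cutting plan exists, Proposition 2.5 gives
$$X(Ta,w)\hookrightarrow X(Tb+K\mathbf 1,\ s+\varepsilon\mathbf 1)$$
with $K$ independent of $T$. Thus $\limsup c_X(T)\le1+\varepsilon/s_p$ for every $\varepsilon>0$, and both functions tend to $1$.

Conversely, suppose $\liminf c_Y(T)=1$. We must find a cutting plan. There are embeddings $Y(Ta,w)\hookrightarrow cX(Tb,s)$ along a sequence with $T\to\infty$, $c>1$ and $c\to1$. Choose $s_0>2\max(s_1,w_1)$ and put $b_0=\sum_{j=1}^p b_j$.

The complement of $cX(Tb,s)$ in $cP(Tb_0,s_0)$ contains $p$ disjoint products of two annuli. The annuli in the $j$th product have areas $cTb_j$ and $c(s_0-s_j)$. Hence
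$$Y(Ta,w)\ \sqcup\ \coprod_{j=1}^p P(Tb_j,\ s_0-s_j)\hookrightarrow cP(Tb_0,s_0).$$
The domain has volume $Tb_0s_0$. Lemma 2.6 gives weights $\tau_{m,m'}>0$ of total $b_0$ with
$$(a,b)=\sum\tau_{m,m'}\,(m,m'),\qquad m\cdot w+\sum_jm'_j(s_0-s_j)=s_0 .$$

Since $s_0-s_j>s_0/2$, each $m'$ has coordinate sum at most one. Summing the coordinates of $b$ shows that this sum is exactly one. If $m'$ is the $j$th unit vector, then $m\cdot w=s_j$. So these weights form a cutting plan. ∎

*Proof of Corollary 1.5.* The upper bound in (1) is Proposition 2.5 with $p=1$, after ordering the widths. For the lower bound, apply Theorem 1.4 with $(d,k)=(w,s)$ and target width $s+\varepsilon$. It gives
$$\delta(a)\le V+sK(1+|V|),\qquad |V|\le V+2K,$$
where $V=sb-w\cdot a$. Take the infimum over $b$ and enlarge $K$.

The equivalence in (2) follows from Theorem 1.3. Its second condition is the integer knapsack problem, which is NP-complete [PS, Ch. 15]. ∎

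## 3. Prospects on extending Theorem 1.3

### 3.1. No bounded number of rounds suffices

The number of rounds of cuts in the proof of Theorem 1.4 depends on the widths. It cannot be bounded in terms of $n$. The example below adapts a standard triangle from the theory of cutting planes; see [Schr, Ch. 23].

**Proposition 3.1.** *Let $R\ge1$ and $t=2R+2$. Put*
$$w=(2t+1,\ t+1,\ t),\qquad s=t(t+1),\qquad a=\big(1,\ R,\ R+\tfrac12\big),$$
*and let $Q=\{m\ge0\mid w\cdot m\le s\}$. Then $a\cdot w=s$ and $a\in Q^{(R)}$. In particular, (1.1) holds with $b=1$. However, $Y(Ta,w)$ does not asymptotically fill $P(T,s)$.*

*Proof.* The affine map
$$A(x,y)=\big(x,\ ty-x,\ (t+1)(1-y)-x\big)$$
has integer coefficients and takes values in the plane $w\cdot m=s$. We have $a=A(1,\frac12)$ and $A(R+1,\frac12)\in Q$. The integer points $A(0,0)$ and $A(0,1)$ lie in every $Q^{(j)}$.

Suppose $A(h,\frac12)\in Q^{(j)}$ with $h\ge1$. A cut of $Q^{(j)}$ pulls back under $A$ to $\alpha x+\beta y\le\lfloor\mu\rfloor$, where $\alpha,\beta\in\mathbb Z$ and
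$$\mu\ge\max(0,\ \beta,\ \alpha h+\beta/2).$$
Evaluate the left side at $(h-1,\frac12)$. If $\alpha\le0$, it is at most $\beta/2\le\max(0,\beta)\le\lfloor\mu\rfloor$. If $\alpha\ge1$, it is at most $\mu-1<\lfloor\mu\rfloor$. Hence $A(h-1,\frac12)\in Q^{(j+1)}$. By induction $a\in Q^{(R)}$. The cuts of $Q$ with coefficients $\lfloor\theta w_i\rfloor$ give (1.1).

Now let $m\in\mathbb Z^3_{\ge0}$ satisfy $m\cdot w=s$, that is,
$$(t+1)(m_1+m_2)+t(m_1+m_3)=t(t+1).$$
Then $t$ divides $m_1+m_2$. If $m_1\ge1$, this forces $m_1+m_2\ge t$ and so $m_1+m_3=0$, which is absurd. Since $a_1>0$, there is no cutting plan, and Theorem 1.3 applies. ∎

### 3.2. Limitations of the method

The long limit in Theorem 1.3 is essential. For example, $P(1,2)$ and $P(2,1)$ are symplectomorphic, although there is no cutting plan for the first from the second.

We do not compute the asymptotics of $c(T)$ when there is no cutting plan. It is natural to ask whether Theorem 1.4 holds with $b+K$ in place of $b+K(1+|V|)$. This would make the cutting stock problem sharp for all packings of a long polydisk by long polydisks, including those that waste volume. Our proof does not give it. The slack $V$ enters only in the bound on the class of the first curve, but every later intersection estimate inherits that error.

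The proof also relies on the ruling of $S^2\times S^2$ and discards bounded errors in length. For these reasons it does not settle the problem of embedding a single polydisk into a ball or an ellipsoid.
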